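\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\pr}{\par\vspace{2mm}\noindent[{\bf Proof}]\quad}
\newcommand{\prend}{\hfill\rule[-1pt]{4pt}{8pt}\par\vspace{3mm}}
\newcommand{\1}{{\bf 1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CA}{{\cal A}}
\newcommand{\CB}{{\cal B}}
\newcommand{\CD}{{\cal D}}
\newcommand{\CE}{{\cal E}}
\newcommand{\CH}{{\cal H}}
\newcommand{\CY}{{\cal Y}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Irr}{{\rm Irr}}
\newcommand{\supp}{{\rm supp}\,}
\newtheorem{thm}{Theorem}
\newtheorem{prn}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Rationality of Orbifold Models in Arbitrary Characteristic}
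\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a self-dual, rational, $C_2$-cofinite vertex operator algebra of
CFT-type over an algebraically closed field of any characteristic $p\geq 0$, and
let $G$ be a finite group of automorphisms of $V$. We prove that $V^G$ is
rational if and only if $p$ does not divide $|G|$, and that its simple modules
then occur in twisted $V$-modules. Nothing is assumed about $V^G$, and the proof
is algebraic. We also show that, in every positive characteristic, the statement
becomes false when the $C_2$-cofiniteness of $V$ is dropped.
\end{abstract}

\section{Introduction}
This paper is about the passage of rationality from a vertex operator algebra
(VOA) $V$ to the fixed point subalgebra $V^G$ of a finite group $G$.
Miyamoto's theorem in \cite{M1} states that, over $\C$, if $V$ is self-dual,
rational, $C_2$-cofinite and of CFT-type, $G$ is cyclic and $V^G$ is
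$C_2$-cofinite, then $V^G$ is rational and its simple modules lie in twisted
$V$-modules. The hypothesis on $V^G$ was removed in \cite{M2}, and solvable
groups were treated by Carnahan and Miyamoto \cite{CM}; see \cite{DRX} for the
simple modules. For a general finite group, McRae \cite{Mc2} reduced the problem
to the $C_2$-cofiniteness of $V^G$, which was proved by Riesen \cite{R}. Sun and
Yang \cite{SY} then removed self-duality.

These rationality theorems rest on complex analysis, through modular invariance
and the tensor category of modules. Our aim is to settle the question in every
characteristic. VOAs in positive characteristic arise in modular moonshine
\cite{BR}, and many rational ones are known \cite{DR,LM1,DLR}. Their twisted Zhu
algebras and conformal blocks are studied in \cite{JMW} and \cite{Gr}, but we
know of no general rationality theorem for their orbifolds.

Throughout, $k$ is an algebraically closed field of characteristic $p\geq0$. A
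VOA is always of CFT-type and defined over $k$. We need only its M\"obius
symmetry and not a Virasoro element, see \S 2.1. Rational means that all
$\N$-graded modules are completely reducible. Our main result is: \\

\noindent
{\bf Theorem \ref{MAIN}}\quad {\it
Let $V$ be a self-dual rational $C_2$-cofinite VOA and $G$ a finite group of
automorphisms of $V$. Then $V^G$ is rational if and only if $|G|\neq0$ in $k$.
In that case every simple $\N$-graded $V^G$-module is a submodule of a simple
$g$-twisted $V$-module for some $g\in G$.} \\

For $k=\C$ this gives a new proof of the rationality obtained in \cite{Mc2,R}.
The theorem comes from two independent results. The first concerns twisted
modules. \\

\noindent
{\bf Theorem \ref{KEY}}\quad {\it
Let $V$ be a self-dual rational $C_2$-cofinite VOA and $g$ an automorphism whose
order is finite and nonzero in $k$. Then every weak $g$-twisted $V$-module is
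completely reducible.} \\

As in \cite{M1,CM,Mc2}, we use a pair of modules whose fusion product contains
$V$. However, we prove neither rigidity nor flatness. We compare two
factorizations of a space of four-point blocks by means of a property of linear
algebra which is insensitive to field extensions. This takes the place of
analytic continuation.

The second result needs neither rationality nor cofiniteness. \\

\noindent
{\bf Theorem \ref{DESC}}\quad {\it
Let $V$ be a simple VOA and $G$ a finite group of automorphisms with $|G|\neq0$
in $k$. Then every $\N$-graded $V^G$-module embeds into $\widetilde M^G$ for
some $G$-equivariant twisted $V$-module $\widetilde M$.} \\

In its strongest form, the orbifold conjecture asks that the rationality of $V$
alone imply that of $V^G$. We disprove this in every positive characteristic,
with a group of order prime to $p$. \\

\noindent
{\bf Theorem \ref{CEX}}\quad {\it
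If $p>0$, there are a self-dual rational VOA $V$ with only one simple
$\N$-graded module and an automorphism $g$, of order $2$ if $p$ is odd and of
order $3$ if $p=2$, such that $V^g$ is not rational.} \\

We do not settle that form of the conjecture over $\C$. There rationality is
known to imply $C_2$-cofiniteness for unitary VOAs \cite{DRXZ} and under certain
finiteness conditions \cite{Liu}. Also, unlike \cite{SY}, we keep the
self-duality assumed in \cite{M1}, and we make no claim about the
$C_2$-cofiniteness of $V^G$.

Section 2 fixes the definitions and proves a finiteness lemma. Blocks on the
projective line are introduced in Section 3 and factorized in Section 4.
Theorem \ref{KEY} is proved in Section 5 and Theorem \ref{DESC} in Section 6.
Section 7 contains the main theorem and the counterexample.

\section{Preliminary results}
\subsection{Notation}
By a VOA we mean a vertex algebra $V=\oplus_{n\geq0}V_n$ over $k$ in the sense
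of \cite{B}, with $Y(a,z)=\sum a_nz^{-n-1}$, such that $\dim V_n<\infty$,
$V_0=k\1$ and $a_n$ has degree $\wt(a)-n-1$. It is equipped with operators
$L^{(j)}$ of degree $-j$, with $L^{(0)}=1$, such that
$\Theta(z)=\sum_{j\geq0}z^jL^{(j)}(-z^{-2})^{\wt}$ satisfies
\begin{equation}\label{MOB}
\begin{gathered}
\Theta(z^{-1})\Theta(z)=1,\\
\Theta(z)Y(a,t)=Y\bigl(\Theta(z+t)a,(z+t)^{-1}-z^{-1}\bigr)\Theta(z).
\end{gathered}
\end{equation}
For a usual VOA over $\C$ these identities hold with $L^{(j)}=L(1)^j/j!$
\cite[\S5]{FHL}. They pass to the reductions of any integral form stable under
these operators; see also \cite{LM2}. Automorphisms preserve the weights and
commute with $\Theta(z)$. We call $V$ simple if it is a simple module over
itself.

For the positive integers $e$ which are nonzero in $k$, we fix primitive $e$-th
roots of unity $\zeta_e$ with $\zeta_{ef}^f=\zeta_e$. If $g^e=1$ for such an
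$e$, and $r\in\frac1e\Z$, we set $V^r=\{a\in V\mid ga=\zeta_e^{er}a\}$. The
local coordinate at a point $o\in{\mathbb P}^1$ is $z_o=z-o$ if $o$ is finite,
and $z_\infty=1/z$.

\subsection{Twisted modules}
\begin{dfn}
A $g$-twisted module at $o$ is a vector space $M$ with a linear map
$Y(\cdot,z):V\otimes M\to M((z_o^{1/e}))$ such that $Y(\1,z)=1$,
$Y(a,z)w\in z_o^rM((z_o))$ for $a\in V^r$, and
\begin{equation}\label{MOD}
\begin{gathered}
F(z,z'):=(z-z')^NY(a,z)Y(b,z')w=(z-z')^NY(b,z')Y(a,z)w,\\
F(z'+t,z')=t^NY(Y(a,t)b,z')w
\end{gathered}
\end{equation}
for $a,b\in V$, $w\in M$ and $N$ large enough in terms of $a$ and $b$.
\end{dfn}

The first line shows that $F$ has bounded poles in both variables, so its Taylor
expansion in $t$ makes sense. It involves only binomial coefficients
$\binom rj\in\Z[1/e]$. For $o=0$ this is the usual reformulation of the Jacobi
identity for weak twisted modules \cite{L1}. In particular the commutator
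formula holds, and any $N\geq0$ with $t^NY(a,t)b\in V[[t]]$ can be used. The
coefficients of $Y(a,z)$ are called modes. Modules at finite points are
identified with modules at $0$ by translation, and $o=0$ unless we say
otherwise.

A module is {\it graded} if $M=\oplus_{n\in\frac1e\Z}M(n)$, with $M(n)=0$ for
$n\ll0$ and with $a_m$ of degree $\wt(a)-m-1$. We use two operations.
\begin{itemize}
\item If $M$ is graded with finite dimensional pieces, the transposed operators
make $M^\vee=\oplus M(n)^*$ a $g^{-1}$-twisted module at $\infty$.
\item If $M$ is a $g$-twisted module at $o$, then by \eqref{MOB} the operators
$Y(\Theta(z)a,z^{-1})$ make it a $g$-twisted module $M^\iota$ at $1/o$. (For
$o\neq0,\infty$ we choose an $e$-th root of $z^{-1}-o$.) This gives an
equivalence between modules at $0$ and at $\infty$.
\end{itemize}
The contragredient module is $M'=(M^\vee)^\iota$. We call $V$ {\it self-dual} if
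$V'\cong V$ as graded modules, so that $V^\iota\cong V^\vee$. We write
$\Omega(M)$ for the space of vectors killed by all modes of negative degree.

\begin{lmm}\label{ELE}
(1) If \eqref{MOD} holds on $M$ and $w\in M$, the span of the vectors $a_mw$ is
stable under all modes. \\
(2) If $M$ is untwisted and $Y(a,z)w\in M[[z]]$ for all $a$ in a generating set
of $V$, then this holds for all $a\in V$, and $a\mapsto a_{-1}w$ is a
homomorphism $V\to M$. We call such $w$ vacuum-like. \\
(3) A nonzero graded module $X$ without proper nonzero graded submodules is
simple. Its lowest piece is $\Omega(X)$. This space is simple under the modes of
degree $0$, and it determines $X$.
\end{lmm}

\pr
(1) Modulo the span we have $F(z'+t,z')\equiv0$. The homogeneous components of
$F$ are Laurent polynomials in $z^{1/e}$ and $z'^{1/e}$, on which the Taylor
expansion is injective. Hence $F\equiv0$, and so $Y(a,z)Y(b,z')w\equiv0$.

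(2) If $Y(a,z)w$ and $Y(b,z)w$ are regular, then $F\in M[[z,z']]$, so
$Y(a_nb,z)w$ is regular. Setting $z'=0$ in \eqref{MOD} gives the homomorphism.

(3) By (1), any nonzero homogeneous vector is sent to a nonzero vector of the
lowest piece by a single homogeneous mode. Applied to the top component of an
arbitrary vector, this shows that $X$ is simple and identifies $\Omega(X)$. The
simplicity of $\Omega(X)$ also follows from (1). Finally, by (1) the graph of an
isomorphism $\Omega(X)\cong\Omega(X_1)$ generates a proper submodule of
$X\oplus X_1$, so $X\cong X_1$.
\prend

A rational VOA is simple, since it is generated by the one-dimensional space
$V_0$.

\subsection{$C_2$-cofiniteness}
Let $C_2(V)$ be the span of the $a_nb$ with $n\leq-2$. Then $V/C_2(V)$ is a
graded commutative algebra under $a_{-1}b$, and $V$ is $C_2$-cofinite if this
algebra has finite dimension. In that case we fix a finite set $B$ of
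homogeneous $g$-eigenvectors of positive weight which spans $\oplus_{n>0}V_n$
modulo $C_2(V)$.

If $M$ is generated by $w$, let $F_dM$ be the span of the coefficients of all
$Y(a^1,z_1)\cdots Y(a^n,z_n)w$ with $\sum\wt(a^i)\leq d$. The following lemma
replaces the spanning set theorems which go back to \cite{GN}.

\begin{lmm}\label{FIN}
Let $V$ be $C_2$-cofinite and let $M$ be a cyclic $g$-twisted module at $o$. \\
(1) $Q={\rm gr}^FM$ is a commutative algebra. It is generated by the symbols of
the modes of the elements of $B$, and these symbols are nilpotent. \\
(2) If $o$ is finite, $M$ is a quotient of a cyclic graded module. Finitely
generated graded modules have finite dimensional pieces.
\end{lmm}

\pr
The operation $\iota$ preserves the filtration and only relabels the symbols, up
to sign, so we may take $o=0$. The symbols commute by the commutator formula.
Thus the cyclic module $Q$ is a quotient of the algebra which they generate.

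For $a\in V_h$, let $\sigma_a(z)\in Q((z^{1/e}))$ be the image of $Y(a,z)w$ in
$F_hM/F_{h-1}M$. By \eqref{MOD}, the coefficients of $Y(Y(a,t)b,z)w$ lie in
$F_{\wt(a)+\wt(b)}M$, and the image of this series in that degree is
$\sigma_a(z+t)\sigma_b(z)$. Hence $\sigma$ is an algebra homomorphism
$V/C_2(V)\to Q((z^{1/e}))$. So $\sigma_b(z)$ is nilpotent for $b\in B$, and its
coefficients lie in every prime ideal of $Q$. This proves (1).

Let $a_m$ act on $M\otimes k[s^{\pm1/e}]$ by $a_m\otimes s^{\wt(a)-m-1}$. The
submodule generated by $w\otimes1$ is $\frac1e\Z$-graded and maps onto $M$. Its
algebra $Q$ is generated by homogeneous nilpotent elements, and only finitely
many nonzero ones have degree below a given bound. So its degrees are bounded
below and its pieces have finite dimension. This proves (2).
\prend

Let $\Irr(V)$ be the set of classes of simple graded untwisted modules $X$,
normalized by $\Omega(X)=X(0)$. Suppose that $V$ is rational and $C_2$-cofinite.
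By Lemma \ref{FIN}, every untwisted module at a finite point is a direct sum of
modules $X\in\Irr(V)$. Applying $\iota$, we see that every untwisted module at
$\infty$ is a direct sum of modules $X^\vee$.

\section{Fusion products}
Let $o_1,\ldots,o_n$ be distinct points of ${\mathbb P}^1$, one of which is
$\infty$, and let $\epsilon_i\in\{0,\pm1\}$ have sum $0$. Let $\CA$ be the ring
of rational functions regular away from these points, and set
$u=\prod_{o_i\neq\infty}(z-o_i)^{\epsilon_i}$. At each $o_i$ we fix a
{\it branch}, that is, an $e$-th root of $u$ in
$z_{o_i}^{\epsilon_i/e}k[[z_{o_i}]]$. Elements of $u^r\CA$ can then be expanded
at every $o_i$.

\begin{dfn}
Let $M_i$ be a $g^{\epsilon_i}$-twisted module at $o_i$, with operators $Y_i$. A
linear form $\beta$ on $W=\otimes_iM_i$ is a block if, for all $a\in V^r$ and
$w\in W$, the series $\beta(Y_i(a,z)w)$ are the expansions of a single function
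$\langle\beta,a,w\rangle\in u^r\CA$. The space of blocks is denoted by
$\CB(M_1,\ldots,M_n)$.
\end{dfn}

By the strong residue theorem (Serre duality on ${\mathbb P}^1$), $\beta$ is a
block if and only if it kills all the vectors
\begin{equation}\label{WARD}
\sum_i\Res_{o_i}f(z)Y_i(a,z)w\,dz,\qquad a\in V^r,\ f\in u^{-r}\CA.
\end{equation}
For example, $\CB(M,N^\vee)$ at $(0,\infty)$ consists of the maps
$M\to\prod_nN(n)$ which commute with the modes. The elements of
$\CB(M_1,M_2,N^\vee)$ at $(0,1,\infty)$ play the role of intertwining operators.

Multiplying all branches by one root of unity does not change $\CB$. At a point
with $\epsilon_i\neq0$ which carries a graded module or the dual of one,
multiplication of the branch by $\zeta$ is undone by the operator
$\zeta^{\pm e\deg}$. So the spaces used below do not depend on the branches, up
to isomorphisms which are natural for degree preserving maps.

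We now leave some of the points {\it vacant}, keeping at least one occupied. Let
$W$ be the tensor product of the modules at the occupied points. Let $\CH$ be
the space of forms $\lambda$ on $W$ with the following property: for each
$a\in V^r$, the series $\lambda(Y_i(a,z)w)$ come from a function
$\langle\lambda,a,w\rangle\in u^r\CA$ whose pole orders at the vacant points are
bounded independently of $w$. For a vacant point $o$, define
$(Y(a,z)\lambda)(w)$ to be the expansion of $\langle\lambda,a,w\rangle$ at $o$.
This is a form of the dual of the fusion product in \cite{HL}, and of the
regular representation in \cite{L2}.

\begin{prn}\label{VAC}
If $o=o_l$ is vacant, $\CH$ is a $g^{\epsilon_l}$-twisted module at $o$.
\end{prn}

\pr
Let $a\in V^r$, $b\in V^s$, and take $N$ as in \eqref{MOD}. For occupied
$o_i,o_j$, the series
$$F_{ij}=(z-z')^N\lambda(Y_i(a,z)Y_j(b,z')w)
=(z-z')^N\lambda(Y_j(b,z')Y_i(a,z)w)$$
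have bounded poles in both variables. Fix $j$ and take a coefficient in the
second variable. The result, as $i$ varies, is the family of expansions of a
function in $u^r\CA$. Its pole orders are bounded independently of the chosen
coefficient, so it lies in a fixed finite dimensional space. The same holds with
the variables exchanged. Hence all $F_{ij}$ are expansions of one element
$F\in u^r\CA\otimes u^s\CA$. The pole orders of $F$ at the vacant points are
bounded independently of $w$.

Expand $F/(z-z')^N$ in $z$ at $o$. Each coefficient lies in $u^s\CA$ and has
pole orders at the vacant points bounded independently of $w$. Its expansion at
an occupied $o_j$ is the corresponding coefficient of
$(Y(a,z)\lambda)(Y_j(b,z')w)$. So the modes preserve $\CH$, and
$(z-z')^N(Y(b,z')Y(a,z)\lambda)(w)$ is the expansion of $F$ at $(o,o)$. By
symmetry we get the first line of \eqref{MOD}. Finally,
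$$F(z'+t,z')=t^N\langle\lambda,Y(a,t)b,w\rangle(z'),$$
because this is true after expansion at an occupied point. Expanding at $o$
gives the second line.
\prend

If $o$ is the only vacant point and $X$ is a module at $o$, the definitions give
\begin{equation}\label{REP}
\Hom_V(X,\CH)=\{\mbox{blocks on }X\otimes W\}.
\end{equation}
If moreover $o$ is finite and untwisted, the vacuum-like vectors of $\CH$ are
the blocks on $W$. So inserting $V$ at such a point does not change the space of
blocks, by Lemma \ref{ELE}(2).

The next lemma is the only place where the proof of Theorem \ref{MAIN} uses
self-duality. It corresponds to Condition I of \cite{M1}.

\begin{lmm}\label{PAIR}
Let $V$ be self-dual and $C_2$-cofinite, and suppose that it has a nonzero
$g$-twisted module. Then there are cyclic graded modules $S$ and $\widetilde S$,
twisted by $g$ and $g^{-1}$, such that $\CB(S,\widetilde S,V^\vee)\neq0$ at the
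points $(0,1,\infty)$.
\end{lmm}

\pr
Let $T$ be the contragredient of a nonzero cyclic graded $g$-twisted module.
Substituting $z-1$ for $z$, we view the pairing of $T$ and $T^\vee$ as a block
at $(1,\infty)$. Inserting $V$ at $0$ gives a nonzero block on
$V\otimes T\otimes T^\vee$. The same form is a block on
$(T^\vee)^\iota\otimes T^\iota\otimes V^\iota$ at $(0,1,\infty)$, since
$\Theta(z)a\in V^r[z,z^{-1}]$ for $a\in V^r$. We have $V^\iota\cong V^\vee$. By
Lemma \ref{FIN}(2), the block has a nonzero pull-back to cyclic graded modules
in the first two places.
\prend

\section{Products of intertwining operators}
In this section $V$ is rational and $C_2$-cofinite. Let $K$ be an algebraic
closure of $k(x)$. Let $M_0,M_x,M_1,N$ be finitely generated graded modules,
twisted by $g,g^{-1},g,g$ respectively, and assume that $N^\vee$ is finitely
generated too. We extend scalars to $K$ and write $\CB_K(M_0,M_x,M_1,N^\vee)$
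for the blocks at $(0,x,1,\infty)$.

For $o\in\{0,1\}$, put $o'=1-o$ and $q=x-o$, and embed $K$ over $k(x)$ into an
algebraic closure $K_o$ of $k((q))$. We need a twisted version of the sewing
theorem of \cite{TUY,NT,DGT}; compare \cite{Gr} for untwisted blocks in positive
characteristic.

\begin{prn}\label{FAC}
The space $\CB_K(M_0,M_x,M_1,N^\vee)$ has finite dimension. For $o=0$ and for
$o=1$, its extension of scalars to $K_o$ is isomorphic to
$$\bigoplus_{X\in\Irr(V)}\CB(M_o,M_x,X^\vee)\otimes
\CB(X,M_{o'},N^\vee)\otimes K_o,$$
where the two factors are taken over $k$ at $(0,1,\infty)$ and $(o,o',\infty)$.
The isomorphism is natural for degree preserving homomorphisms.
\end{prn}

\pr
{\it Step 1: rescaling.}
Put $t=z-o$ and $\xi=t/q$. Then $u=u_Lu_R$ with $u_L=\xi/(\xi-1)$ and
$u_R=z-o'$. We place $W_L=M_o\otimes M_x$ at $\xi=0,1$, with $\xi=\infty$
vacant, and $W_R=M_{o'}\otimes N^\vee$ at $z=o',\infty$, with $z=o$ vacant. Let
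$\CH_L$ and $\CH_R$ be the untwisted modules given by Proposition \ref{VAC}.

For $a\in V^r$ of weight $h$, consider the functions
$\varphi=\varphi_L\varphi_R$ with
\begin{align*}
\varphi_L&=\textstyle\sum_{i\geq0}c_i\xi^{-i}
\in u_L^{-r}k[\xi^{-1},(\xi-1)^{-1}],\\
\varphi_R&=\textstyle\sum_{j\geq0}d_jt^j\in u_R^{-r}k[z,(z-o')^{-1}].
\end{align*}
The series shown are the expansions at the vacant points. We expand $\varphi$ as
$\sum_jd_jq^j\xi^j\varphi_L$ at $\xi=0,1$, and as
$\sum_ic_iq^it^{-i}\varphi_R$ at $z=o',\infty$. This amounts to a choice of
branches, and all coefficients lie in $k[[q]]$. For $v\in W_L$ and $w\in W_R$,
set
\begin{align*}
a\{\varphi\}v&=\textstyle\sum_{\xi=0,1}\Res\,\varphi\,\xi^{h-1}Y(a,\xi)v\,d\xi,\\
a\{\varphi\}w&=\textstyle\sum_{z=o',\infty}\Res\,\varphi\,t^{h-1}Y(a,z)w\,dz.
\end{align*}
Let $C$ be the quotient of $W_L\otimes W_R\otimes k[[q]]$ by the submodule
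spanned by all
\begin{equation}\label{REL}
a\{\varphi\}v\otimes w+v\otimes a\{\varphi\}w.
\end{equation}
By partial fractions, the functions $t^{h-1}\varphi$ span $u^{-r}\CA$ over
$K_o$. On a graded module we have $q^{\deg}Y(a,\xi)q^{-\deg}=q^hY(a,q\xi)$. So
the operator $q^{\deg}$ on $W_L$ carries \eqref{REL} to \eqref{WARD}, and the
blocks over $K_o$ form the dual of $C\otimes K_o$.

{\it Step 2: $C$ is finitely generated over $k[[q]]$.}
For this we may assume that the four modules are cyclic. Give $C$ the total
filtration of Lemma \ref{FIN}. Then ${\rm gr}\,C$ is a quotient of the algebra
$Q_1\otimes\cdots\otimes Q_4\otimes k[[q]]$ modulo the symbols of the operators
\eqref{REL} with $a\in B$. Take for $u^r\varphi$ one of
$$\xi^{-j},\qquad(\xi-1)^{-j},\qquad(z-o')^{-j},\qquad z^j\qquad(j\geq0).$$
At one of the four points the pole order of $\varphi$ increases by one with $j$,
and the leading coefficient is a unit of $k[[q]]$. At the other three points the
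pole orders stay bounded. By induction on $j$, all the generators become
$k[[q]]$-linear combinations of finitely many of them. These are nilpotent, so
${\rm gr}\,C$ and $C$ are finitely generated.

Since the quotient by \eqref{WARD} commutes with field extensions, it follows
that $\CB_K$ has finite dimension and that
$\CB_K\otimes K_o\cong\Hom(C,k[[q]])\otimes K_o$.

{\it Step 3: the constant term of a block.}
Let $\Omega_L$ be the space of forms on $W_L$ which kill all $a\{\varphi_L\}v$
with $c_0=0$. Let $\Omega_R$ be the space of forms on $W_R$ which kill all
$a\{\varphi_R\}w$ with $d_0=0$. They have finite dimension by the argument of
Step 2, and they lie in $\CH_L$ and $\CH_R$ by the strong residue theorem.

At a vacant point, let $a[m]$ be the coefficient of $\xi^{-m-h}$, or of
$t^{-m-h}$, in the vertex operator of $a$. On $X$ it has degree $-m$, and on
$X^\vee$ it acts by the transpose. If a function $\psi$ has the expansion
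$\sum\psi_m\xi^m$, or $\sum\psi_mt^m$, at the vacant point, the residue theorem
gives
\begin{equation}\label{RES}
\begin{aligned}
\lambda(a\{\psi\}v)&=\textstyle\sum_m\psi_m(a[m]\lambda)(v)&&(\lambda\in\CH_L),\\
\rho(a\{\psi\}w)&=-\textstyle\sum_m\psi_m(a[m]\rho)(w)&&(\rho\in\CH_R).
\end{aligned}
\end{equation}
So $\Omega_L$ is the common kernel of the $a[m]$ with $m<0$, and $\Omega_R$ is
that of the $a[m]$ with $m>0$. The modules $\CH_L$ and $\CH_R$ are completely
reducible, so \eqref{REP} gives
\begin{align*}
\Omega_L&=\textstyle\bigoplus_XX(0)^*\otimes\CB(M_o,M_x,X^\vee),\\
\Omega_R&=\textstyle\bigoplus_XX(0)\otimes\CB(X,M_{o'},N^\vee).
\end{align*}
Let $\beta\in\Hom(C,k[[q]])$ have constant term $\beta_0$. By \eqref{REL},
$$d_0\,\beta_0(a\{\varphi_L\}v\otimes w)
+c_0\,\beta_0(v\otimes a\{\varphi_R\}w)=0.$$
Taking $c_0=0$, and then $d_0=0$, we get $\beta_0\in\Omega_L\otimes\Omega_R$.
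Taking $c_0d_0\neq0$, we get $(a[0]\otimes1-1\otimes a[0])\beta_0=0$. By Lemma
\ref{ELE}(3) and Schur's lemma,
\begin{equation}\label{TOP}
\beta_0\in\textstyle\bigoplus_X{\rm id}_{X(0)}\otimes\CB(M_o,M_x,X^\vee)
\otimes\CB(X,M_{o'},N^\vee).
\end{equation}

{\it Step 4: sewing.}
Let $\lambda\in\CB(M_o,M_x,X^\vee)$ and $\rho\in\CB(X,M_{o'},N^\vee)$. View
$\lambda$ as a family of maps $\lambda_n:W_L\to X(n)$, and set
$$(\lambda*\rho)(v\otimes w)=\sum_{n\geq0}q^n\rho(\lambda_n(v)\otimes w).$$
By \eqref{RES}, the values of $\lambda*\rho$ on the two terms of \eqref{REL} are
$$\pm\sum_{i,j,n}c_id_j\,q^{i+n}\rho\bigl(a[j-i]\lambda_n(v)\otimes w\bigr),$$
with opposite signs. The sum converges $q$-adically, because its terms vanish
for $j>i+n$. Thus $\lambda*\rho\in\Hom(C,k[[q]])$, and its constant term is
${\rm id}_{X(0)}\otimes\lambda\otimes\rho$. By \eqref{TOP}, the resulting map
$$\bigoplus_X\CB(M_o,M_x,X^\vee)\otimes\CB(X,M_{o'},N^\vee)\otimes k[[q]]
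\longrightarrow\Hom(C,k[[q]])$$
of free modules of finite rank is bijective modulo $q$. So it is bijective. All
the maps used are natural.
\prend

\section{Key Theorem}
\begin{thm}\label{KEY}
Let $V$ be a self-dual rational $C_2$-cofinite VOA and $g$ an automorphism whose
order is finite and nonzero in $k$. Then every weak $g$-twisted $V$-module is
completely reducible.
\end{thm}

\pr
We may assume that a nonzero $g$-twisted module exists. Call a graded
$g$-twisted module $M$ {\it small} if $M$ and $M^\vee$ are finitely generated.
We first show that every degree preserving surjection $\pi:E\to M$ of small
modules splits.

Let $P$ be a functor of two small modules with values in vector spaces,
contravariant in the first and covariant in the second. Consider the property
\begin{equation}\label{STAR}
\pi^*:\frac{P(M,M)}{\pi_*P(M,E)}\longrightarrow\frac{P(E,M)}{\pi_*P(E,E)}
\quad\mbox{is injective.}
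\end{equation}
It passes to direct sums and direct summands. It holds for $P$ if and only if it
holds after an extension of the field. It also holds when
$P(A,N)=P_1(A)\otimes P_2(N)$ and $P_1(M)\to P_1(E)$ is injective, because then
the map \eqref{STAR} is this injection tensored with the cokernel of $P_2(\pi)$.

Take $S$ and $\widetilde S$ from Lemma \ref{PAIR}, and let
$P(A,N)=\CB_K(A,\widetilde S,S,N^\vee)$. Proposition \ref{FAC} with $o=0$ gives
$$P(A,N)\otimes K_0\cong\bigoplus_X\CB(A,\widetilde S,X^\vee)\otimes
\CB(X,S,N^\vee)\otimes K_0.$$
The pull-back of blocks along a surjection is injective, so $P$ satisfies
\eqref{STAR}. Now take $o=1$. The term $X=V$ shows that $P(A,N)\otimes K_1$ has
the natural direct summand
$$\CB(S,\widetilde S,V^\vee)\otimes\CB(A,N^\vee)\otimes K_1,$$
whose first factor is nonzero. Hence the functor $\CB(A,N^\vee)$ satisfies
\eqref{STAR}. Since $\pi^*({\rm id}_M)=\pi_*({\rm id}_E)$, there is
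$s\in\CB(M,E^\vee)$ with $\pi s={\rm id}_M$. The component of $s$ of degree $0$
splits $\pi$.

Now let $E$ be any finitely generated graded module, generated in degrees
$\leq d_0$. Let $J$ be the intersection of its maximal graded submodules. A
completely reducible graded quotient of $E$ has length at most
$\sum_{n\leq d_0}\dim E(n)$. So $E/J$ is a finite direct sum of simple modules,
and it is small.

For $d\geq d_0$, let $E_d\subset E$ be the annihilator of the submodule of
$E^\vee$ generated by $\oplus_{n\leq d}E(n)^*$. Then $E/E_d$ is small. As $E_d$
vanishes in degrees $\leq d$, it lies in every maximal graded submodule. By the
first part, $J/E_d$ is a direct summand of $E/E_d$. It is therefore finitely
generated, and by the definition of $J$ it has no simple graded quotient. So
$J=E_d$ for all $d\geq d_0$, and $J=0$.

Thus finitely generated graded modules are completely reducible. By Lemma
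\ref{FIN}(2), every $g$-twisted module is a sum of quotients of such modules.
\prend

\section{Orbifold model}
In this section $V$ is a simple VOA and $G$ is a finite group of automorphisms.
We write $U=V^G$ and $\Tr=\sum_{h\in G}h$, with $G$ acting diagonally on
tensors.

For $v=v_1\otimes\cdots\otimes v_n$ with $v_i\in V_{h_i}$, set
$$N_{ij}=h_i+h_j,\qquad N_i=\sum_{j\neq i}N_{ij},\qquad
\Delta=\prod_{i<j}(z_i-z_j)^{N_{ij}}.$$
The series $\Delta\,Y(v_1,z_1)\cdots Y(v_n,z_n)\1$ lies in
$V[[z_1,\ldots,z_n]]$ and does not depend on the order of the operators. We
denote its quotient by $\Delta$ by $\CY(v;z)$.

\subsection{Two identities}
For each $g\neq1$ choose a homogeneous $b_g\in V$ with $c_g:=b_g-gb_g\neq0$. For
any tensor $a$, we have
\begin{equation}\label{BEN}
\begin{aligned}
a\otimes\bigotimes_{g\neq1}c_g
&=\sum_{h\in G}ha\otimes\bigotimes_{g\neq1}(hb_g-gb_g)\\
&=\sum_{J\subseteq G\setminus\{1\}}
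\Tr\Bigl(a\otimes\bigotimes_{g\in J}b_g\Bigr)
\otimes\bigotimes_{1\neq g\notin J}(-gb_g),
\end{aligned}
\end{equation}
where each factor keeps its place. The first equality holds because the terms
with $h\neq1$ vanish. This is a multilinear form of Benson's identity from
invariant theory, see \cite{Fo}. Part (2) of the next lemma is an analogue of
the Galois coordinates of \cite{CHR}.

\begin{lmm}\label{GAL}
(1) For each $g\neq1$ there is a homogeneous $\tilde c_g\in V$ such that
$t^{\wt(c_g)+\wt(\tilde c_g)}Y(\tilde c_g,t)c_g\in\1+tV[[t]]$. \\
(2) There are finitely many homogeneous $x^i,y^i\in V$ and $n_i\in\Z$ such that
$\sum_i(gx^i)_{n_i}(hy^i)=\delta_{g,h}\1$ for all $g,h\in G$.
\end{lmm}

\pr
By Lemma \ref{ELE}(1), some mode of a homogeneous vector sends $c_g$ to $\1$.
Comparing weights gives (1).

Let $Z$ be the submodule of $V^{\oplus G}$ generated by the vectors
$(hy)_{h\in G}$ with $y\in V$. Expanding as in \eqref{BEN}, we see that the
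coefficients of
$$\Bigl(\Delta\,\CY\bigl(\textstyle\bigotimes_{g\neq1}(hb_g-gb_g);z\bigr)
\Bigr)_{h\in G}$$
lie in $Z$. The components with $h\neq1$ vanish. The component with $h=1$ does
not, since $Y(a,z)$ is injective for $a\neq0$: its kernel is a submodule by
locality, and it does not contain $\1$. As $V$ is simple, $Z$ contains
$(\delta_{h,1}\1)_h$. Lemma \ref{ELE}(1) now gives (2) for $g=1$. Applying $g$
gives the general case.
\prend

\subsection{Correlation functions}
From now on $|G|\neq0$ in $k$. Let $M$ be an $\N$-graded $U$-module, and fix
$m\in M(d)$ and $m'\in M(d')^*$. Define $\phi=\phi_{m',m}\in V^*$ by
$$\phi(a)=|G|^{-1}\langle m',Y(\Tr\,a,1)m\rangle.$$
For $v\in V_{h_1}\otimes\cdots\otimes V_{h_n}$, set
$$\Phi(v)=\phi\bigl(\CY(v;z_1-1,\ldots,z_n-1)\bigr),\qquad
P(v)=z_1^{h_1}\cdots z_n^{h_n}\Delta\,\Phi(v).$$
Then $P(v)\in k[[z_1-1,\ldots,z_n-1]]$. The functions $\Phi$ are $G$-invariant
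and symmetric. They have the {\it product property}: a factor $\1$ may be
omitted, and the substitution $z_i=z_j+t$ replaces $v_i\otimes v_j$ by
$Y(v_i,t)v_j$ at the point $z_j$.

\begin{lmm}\label{SCA}
Let $I\subseteq\{1,\ldots,n\}$ and $v=v_I\otimes v_{I^c}$, where $v_I$ is
$G$-invariant. If we replace $z_i$ by $sz_i$ for $i\in I$, then $P(v)$ becomes a
Laurent polynomial in $s$ with exponents between $-d$ and
$d'+\sum_{i\in I}N_i$.
\end{lmm}

\pr
By averaging we may assume that $v_{I^c}$ is invariant too. Let $\Delta_I$ and
$\Delta_{I^c}$ be the factors of $\Delta$ belonging to the two sets. Then
$A=\Delta_I\CY(v_I;z_I-1)$ and $A'=\Delta_{I^c}\CY(v_{I^c};z_{I^c}-1)$ are power
series with coefficients in $U$. Since $sz_i-1=(s-1)+s(z_i-1)$, the
associativity in $V$ gives
$$P(v)(sz_I,z_{I^c})=\prod_iz_i^{h_i}\cdot
\frac{\Delta(sz_I,z_{I^c})}{\Delta_I(z)\Delta_{I^c}(z)}\cdot
\phi\bigl(Y(s^{\wt}A,s-1)A'\bigr).$$
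The middle factor is a polynomial, of degree at most $\sum_{i\in I}N_i$ in $s$.

For $a,a'\in U$, the series $\phi(Y(s^{\wt}a,s-1)a')$ is the expansion at $s=1$
of the rational function $\langle m',Y(s^{\wt}a,s)Y(a',1)m\rangle$. This
function has poles only at $0,1,\infty$. As $M$ is $\N$-graded, their orders are
at most $d$ at $0$ and at most $d'$ at $\infty$. Finally, every coefficient of
the left side in the variables $z_i-1$ is regular at $s=1$. The lemma follows.
\prend

We attach a support to any $P\in k[[z_1-1,\ldots,z_n-1]]$. Let $\CD$ be the
commutative algebra generated by the operators $z_i^j\partial_i^{(j)}$, where
$\partial^{(j)}$ is the $j$-th divided derivative. Put $\Lambda=k$ if $p=0$, and
let $\Lambda=\Z_p$ be the ring of $p$-adic integers if $p>0$. For
$\lambda\in\Lambda^n$, the operator $z_i^j\partial_i^{(j)}$ multiplies the power
series $z^\lambda$ by $\binom{\lambda_i}j$. This identifies $\CD$ with the
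polynomial functions on $\Lambda^n$ if $p=0$, and with the locally constant
functions $\Lambda^n\to k$ if $p>0$ (Mahler's theorem).

Let $\supp P\subseteq\Lambda^n$ be the zero set of the annihilator of $P$ in
$\CD$, and write $\lambda_I=\sum_{i\in I}\lambda_i$. We use three facts.
\begin{itemize}
\item[(a)] The support of a finite sum lies in the union of the supports.
\item[(b)] If $P(sz_I,z_{I^c})=\sum_js^jP_j$ is a Laurent polynomial in $s$,
then $\lambda_I$ is one of its exponents for every $\lambda\in\supp P$. Indeed,
comparing the powers of $s-1$ shows that a function $f(\lambda_I)$ sends $P$ to
$\sum_jf(j)P_j$.
\item[(c)] If $\supp P$ is finite, then $P$ is a linear combination of the
$z^\lambda$ with $\lambda\in\supp P$. The coefficients are polynomials in the
$\log z_i$ if $p=0$, and constants if $p>0$. Indeed, the pairing
$(f,P)\mapsto(fP)(1,\ldots,1)$ identifies the power series with $\CD^*$. For
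$p=0$ we apply the Nullstellensatz. For $p>0$, every ideal of $\CD$ is the full
ideal of its zero set.
\end{itemize}

Let $\CE\subset k[[z-1]]$ be the algebra generated by the $z^\lambda$ with
$\lambda\in\Q\cap\Lambda$, together with $\log z$ if $p=0$. For a point
$\lambda$ of $\supp P(v)$, we put $\lambda_i^*=N_i-\lambda_i$.

\begin{prn}\label{ALG}
We have $P(v)\in\CE^{\otimes n}$. There is a constant $\kappa(h_1)$, independent
of $n$, $v_2,\ldots,v_n$, $m$ and $m'$, such that every $\lambda\in\supp P(v)$
satisfies $\lambda_1\geq-d-\kappa(h_1)$ and $\lambda_1^*\geq-d'-\kappa(h_1)$.
\end{prn}

\pr
Enlarge $v$ to a tensor $\hat v$ as follows. Adjoin three copies of
$\bigotimes_{g\neq1}c_g$, at sets of indices $T_1,T_2,T_3$ with union $T$. For
each $\tau\in T$ carrying $c_g$, adjoin one more index $\tilde\tau$ carrying
$\tilde c_g$. By \eqref{BEN}, Lemma \ref{SCA}, (a) and (b), every
$\hat\lambda\in\supp P(\hat v)$ has the following property. For $l=1,2,3$ and
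every set $I$ of indices disjoint from $T_l$, there is $J\subseteq T_l$ with
\begin{equation}\label{SUP}
\hat\lambda_{I\cup J}\in\Z,\qquad\hat\lambda_{I\cup J}\geq-d,\qquad
\hat\lambda^*_{I\cup J}\geq-d'.
\end{equation}

There are finitely many ways to choose the sets $J=J(l,I)$ and the integers
$\hat\lambda_{I\cup J}$. Each choice is a linear system for $\hat\lambda$ with
integer coefficients. Let $\xi$ be a real solution of the homogeneous system.
Take for $I$ the indices outside $T_l$ at which $\xi_i>0$, and then those at
which $\xi_i<0$. Adding the two resulting inequalities, we get
$$\sum_{i\notin T_l}|\xi_i|\leq\sum_{i\in T_l}|\xi_i|\qquad(l=1,2,3).$$
So each of three disjoint sets carries at least half of $\sum_i|\xi_i|$, which
forces $\xi=0$. Each system therefore has full rank. As $\Lambda$ is a domain of
characteristic $0$, the support of $P(\hat v)$ is a finite set of rational
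points. By (c), $P(\hat v)$ lies in a tensor power of $\CE$.

Now set $z_{\tilde\tau}=z_\tau$ for all $\tau\in T$. By Lemma \ref{GAL}(1) and
the product property, $P(\hat v)$ becomes
\begin{equation}\label{DIA}
\pm R(z_T)\prod_{i\leq n,\ \tau\in T}
(z_i-z_\tau)^{N_{i\tau}+N_{i\tilde\tau}}\cdot P(v),
\end{equation}
where $R$ is a nonzero homogeneous polynomial which does not depend on $v$. The
terms of highest degree in $z_T$ show that $P(v)\in\CE^{\otimes n}$.

Let $\lambda\in\supp P(v)$, and put
$N'=\sum_{\tau\in T}(N_{1\tau}+N_{1\tilde\tau})$, which depends only on $h_1$.
The terms of \eqref{DIA} of lowest degree in $z_T$ show that there is
$\hat\lambda\in\supp P(\hat v)$ with
\begin{equation}\label{LIFT}
\hat\lambda_1=\lambda_1+N',\qquad
\hat\lambda_\tau+\hat\lambda_{\tilde\tau}\leq\kappa_0\quad(\tau\in T).
\end{equation}
Here $\kappa_0$ is the sum of the $N_{ij}$ over all ordered pairs of distinct
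new indices. Let $\sigma_l$ be the sum of the positive $\hat\lambda_\tau$ with
$\tau\in T_l$. Apply \eqref{SUP} with $l=2$ and
$I=\{1\}\cup\{\tilde\tau\mid\tau\in T_1,\ \hat\lambda_\tau>0\}$. This gives
$$-d\leq\hat\lambda_1+|G|\kappa_0-\sigma_1+\sigma_2.$$
The same holds with $T_1$ and $T_2$ exchanged. Adding the two, we obtain
$\lambda_1\geq-d-|G|\kappa_0-N'$.

In the same way, the terms of \eqref{DIA} of highest degree in $z_T$ give a
point $\hat\lambda$ for which \eqref{LIFT} holds with $\hat\lambda^*,\lambda^*$
in place of $\hat\lambda,\lambda$. The last inequality of \eqref{SUP} then gives
$\lambda_1^*\geq-d'-|G|\kappa_0-N'$.
\prend

\subsection{Monodromy}
Take $e=|G|$. For $g\in G$, let $\CH_g\subset V^*$ be the $g$-twisted module at
$0$ given by Proposition \ref{VAC} for the following data. The module $V$ is
placed at $1$, the points $0$ and $\infty$ are vacant, and $u=z$. The branch is
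$z^{1/e}$ at $0$ and takes the value $1$ at $1$.

\begin{prn}\label{DEC}
We have $\phi=\sum_{g\in G}\phi_g$ with $\phi_g\in\CH_g$. The pole order of
$Y(a,z)\phi_g$ is bounded in terms of $a$ and $d$ only.
\end{prn}

\pr
Let $\mu$ be the automorphism of $\CE$ given by
$z^{j/f}\mapsto\zeta_f^jz^{j/f}$, and by $\log z\mapsto\log z+1$ if $p=0$. It
commutes with the divided derivatives, and its $\zeta_e^{er}$-eigenspace is
$z^rk[z^{\pm1}]$. By Proposition \ref{ALG} we can apply $\mu$ to $\Phi(v)$ in
any set $I$ of variables; call this operation $\mu_I$. It is the same as scaling
those variables by $s$, applying $\mu$ in $s$ and setting $s=1$. So Lemma
\ref{SCA} gives
\begin{equation}\label{INV}
\mu_I\Phi(v_I\otimes v_{I^c})=\Phi(v_I\otimes v_{I^c})
\quad\mbox{if $v_I$ is $G$-invariant.}
\end{equation}

Let $\Psi(x,y)$ depend bilinearly on two more vectors $x$ and $y$, placed at two
new points. Write $\mu_x$ and $\mu_y$ for $\mu$ in these two variables. Put
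$$\gamma_\eta\Psi=\sum_i\Res_t\,t^{n_i}\Psi(x^i,y^i),$$
where the two points are set equal to $\eta+t$ and $\eta$. Then $\gamma_\eta$
commutes with $\mu$ in the old variables, and it turns $\mu_x\mu_y$ into $\mu$
in the variable $\eta$. By Lemma \ref{GAL}(2) and the product property,
\begin{equation}\label{CON}
\gamma_\eta\Phi(v\otimes gx\otimes hy)=\delta_{g,h}\Phi(v).
\end{equation}
Define
$$\Phi_h(v)=\gamma_\eta\,\mu_x\Phi(v\otimes x\otimes hy).$$
A priori this depends on $\eta$. It has the product property in the variables of
$v$, so it also satisfies \eqref{CON}, with a new variable $\eta'$.

Write $v=a\otimes v'$, where the tensor $a$ occupies the set $I$. Since
$\sum_hha\otimes hy$ is invariant, \eqref{INV} gives
$$\mu_x\sum_h\Phi(ha\otimes v'\otimes x\otimes hy)
=\mu_I\mu_x\mu_y\sum_h\Phi(ha\otimes v'\otimes x\otimes hy).$$
Applying $\gamma_\eta$, we obtain
\begin{equation}\label{SUM}
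\sum_h\Phi_h(ha\otimes v')=\mu_I\Phi(a\otimes v').
\end{equation}
For $I=\emptyset$ this says that $\Phi=\sum_h\Phi_h$. Next, replace $a$ by
$a\otimes y$ and $v'$ by $v'\otimes gx$ in \eqref{SUM}, and apply
$\gamma_{\eta'}$. The result is
$$\Phi_g(ga\otimes v')
=\mu_I\,\gamma_{\eta'}\,\mu_y\Phi(a\otimes v'\otimes gx\otimes y).$$
Comparing this with its own case $I=\emptyset$, we get
\begin{equation}\label{TWI}
\Phi_g(ga\otimes v')=\mu_I\Phi_g(a\otimes v').
\end{equation}
We also see that $\Phi_g$ does not depend on $\eta$. For large $N$ the function
$\prod_i(\eta-z_i)^N\Delta\,\Phi_g(v)$ lies in $\CE^{\otimes(n+1)}$. Taking its
top coefficient in $\eta$ shows that $\Delta\,\Phi_g(v)\in\CE^{\otimes n}$.

For $b\in V$ we can therefore define $\phi_g(b)=\Phi_g(b)|_{z_1=1}$, and
$\phi=\sum_g\phi_g$. The series $\phi_g(Y(a,z-1)b)$ is the expansion at $1$ of
$\Phi_g(a\otimes b)(z,1)$. If $ga=\zeta_e^{er}a$, this function lies in
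$z^rk[z^{\pm1},(z-1)^{-1}]$ by \eqref{TWI}.

Finally, let $a$ have weight $h$. By Proposition \ref{ALG}, the pole orders of
$z_1^h\Phi(a\otimes v')$ at $z_1=0$ and at $z_1=\infty$ are at most
$d+\kappa(h)$ and $d'+\kappa(h)$, for all $v'$. The function
$\Phi_g(a\otimes b)(z_1,1)$ is obtained from such functions by operations in the
other variables, which preserve these bounds. So $\phi_g\in\CH_g$, with the
stated bound.
\prend

A {\it $G$-equivariant twisted module} is a space $\widetilde M$ with operators
$Y(a,z)$ and an action of $G$, such that $hY(a,z)h^{-1}=Y(ha,z)$ and
$\widetilde M$ is a sum of subspaces $\widetilde M_g$ $(g\in G)$ which are
$g$-twisted modules.

\begin{thm}\label{DESC}
Let $V$ be a simple VOA and $G$ a finite group of automorphisms with $|G|\neq0$
in $k$. Then every $\N$-graded $V^G$-module embeds into $\widetilde M^G$ for
some $G$-equivariant twisted $V$-module $\widetilde M$.
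\end{thm}

\pr
For $\psi\in\CH_g$, the series $(Y(a,z)\psi)(b)$ is obtained by viewing
$\psi(Y(a,z-1)b)$ as an element of $k[z^{\pm1/e},(z-1)^{-1}]$ and expanding it
at $0$. This rule does not mention $g$, so it defines operators on
$\sum_g\CH_g\subset V^*$. With the action of $G$ on $V^*$, this sum is a
$G$-equivariant twisted module.

Let $m'$ run over $\bigcup_{d'}M(d')^*$. Let $\widetilde M_g$ be the space of
families $(\psi_{m'})$ in $\CH_g$ such that, for each $a$, the pole orders of
the $Y(a,z)\psi_{m'}$ are bounded. It is stable under the modes by the
commutator formula, so it is a $g$-twisted module. Put
$\widetilde M=\sum_g\widetilde M_g\subset\prod_{m'}V^*$.

By Proposition \ref{DEC}, the map $m\mapsto(\phi_{m',m})_{m'}$ sends $M$ into
$\widetilde M^G$. It is injective since $\phi_{m',m}(\1)=\langle m',m\rangle$.
For $a\in U$, \eqref{MOD} on $M$ gives $Y(a,z)\phi_{m',m}=\phi_{m',Y(a,z)m}$, so
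it is a $U$-homomorphism.
\prend

\section{Rationality of orbifold model}
\subsection{The main theorem}
\begin{thm}\label{MAIN}
Let $V$ be a self-dual rational $C_2$-cofinite VOA and $G$ a finite group of
automorphisms of $V$. Then $V^G$ is rational if and only if $|G|\neq0$ in $k$.
In that case every simple $\N$-graded $V^G$-module is a submodule of a simple
$g$-twisted $V$-module for some $g\in G$.
\end{thm}

\pr
Suppose that $|G|=0$ in $k$. Lemma \ref{GAL}(2) gives
$\sum_ix^i_{n_i}\Tr\,y^i=\1$, so $\Tr\,V$ is a nonzero graded submodule of
$V^G$. It does not contain $\1$, because $\Tr\,V_0=0$. Thus $V^G$ is not simple,
and so it is not rational.

Suppose that $|G|\neq0$. Let $M$ be an $\N$-graded $V^G$-module, and embed it
into $\widetilde M^G$ by Theorem \ref{DESC}. By Theorem \ref{KEY},
$\widetilde M$ is a sum of simple twisted modules, and hence a direct sum of
them. This already gives the last assertion.

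Let $N$ be a graded submodule of $M$, and let $\widetilde N$ be the span of the
vectors $a_mw$ with $a\in V$ and $w\in N$. It is stable under $G$, and under the
modes by Lemma \ref{ELE}(1). Since $\Tr(a_mw)=(\Tr\,a)_mw$, we have
$\widetilde N^G=N$. Choose a projection $\widetilde M\to\widetilde N$ which
commutes with the modes, and average its conjugates under $G$. The result
restricts to a $V^G$-linear projection $M\to N$. Its component of degree $0$ is
again such a projection. So every graded submodule of $M$ has a graded
complement, and $M$ is completely reducible.
\prend

\subsection{The necessity of $C_2$-cofiniteness}
Assume that $p>0$. Let $L$ be the $E_8$ lattice, and let $V_{L,\Z}$ be the
vertex subring of the lattice VOA generated by the $e^\alpha$ for the roots
$\alpha$. It is an integral form, it is stable under the operators $L(1)^j/j!$,
and it is unimodular for the invariant bilinear form \cite{B,BR,DG,Mc1}. So
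$A=V_{L,\Z}\otimes k$ is a self-dual VOA.

\begin{lmm}\label{E8}
For any $A$-module $M$, every vector of $\Omega(M)$ is vacuum-like.
\end{lmm}

\pr
Let $x_\alpha$ be the restriction of $e^\alpha_0$ to $\Omega(M)$. By Lemma
\ref{ELE}(2), it is enough to show that all $x_\alpha$ vanish. The commutator
$[x_\alpha,x_\beta]$ is $0$ if $(\alpha,\beta)=0$, and is
$\pm x_{\alpha+\beta}$ if $(\alpha,\beta)=-1$. If $(\alpha,\beta)>0$, then
$Y(e^\alpha,z)Y(e^\beta,z)=0$ by \eqref{MOD}, and the coefficient of $z^{-2}$
gives $x_\alpha x_\beta=0$.

Let $x_0,\ldots,x_8$ correspond to the lowest root and the simple roots, that
is, to the nodes of the affine Dynkin diagram. Then $x_i^2=0$. For non-adjacent
nodes $x_ix_j=x_jx_i$, and for adjacent nodes $x_ix_jx_i=x_i[x_j,x_i]=0$. So a
nonzero monomial in the $x_i$ is a reduced word of a fully commutative element
of the affine Weyl group of type $E_8$. This group, which is $E_9$ in the
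notation of \cite{St}, has only finitely many such elements \cite{St}. Hence the
non-unital algebra $\mathfrak m$ generated by the $x_i$ is nilpotent.

Every root is reached from a simple root or from the lowest root by adding
simple roots one at a time, so $x_\alpha\in\mathfrak m$ for all $\alpha$. Every
root is a sum of two roots, so $x_i\in\mathfrak m^2$. Thus
$\mathfrak m=\mathfrak m^2$, and $\mathfrak m=0$.
\prend

\begin{thm}\label{CEX}
If $p>0$, there are a self-dual rational VOA $V$ with only one simple
$\N$-graded module and an automorphism $g$, of order $2$ if $p$ is odd and of
order $3$ if $p=2$, such that $V^g$ is not rational.
\end{thm}

\pr
{\it The algebra.}
Put $q_i=p^{2i}$. Let $A^{(i)}$ be the space $A$ with the operators
$Y(a,z^{q_i})$ and $\Theta(z^{q_i})$, and with all weights multiplied by $q_i$.
Since $(z+t)^{q_i}=z^{q_i}+t^{q_i}$, this is again a self-dual VOA. Let
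$$V=\bigotimes_{i\geq0}A^{(i)}$$
be the union of the finite tensor products. Only finitely many factors
contribute to each weight, so $V$ is a self-dual VOA. It is simple, because
$V^\vee\cong V^\iota$ is generated by $V_0^*$, so that every nonzero graded
submodule of $V$ contains $\1$. (The Virasoro element of $A^{(0)}$ is one for
$V$ in the sense of \cite{DR}, as the other factors have weights divisible by
$p$ and zero first derivative.)

{\it $V$ is rational.}
Let $M$ be an $\N$-graded module and $a\in A^{(i)}$. Then
$Y(a,z+t)=Y(Y(a,t)\1,z)$ is a series in $t^{q_i}$, so $Y(a,z)$ is a series in
$z^{q_i}$. Replacing $z^{q_i}$ by $z$ makes $M$ an $A$-module. By Lemma
\ref{E8}, applied to each factor, all vectors of $\Omega(M)$ are vacuum-like.

Let $V[j]$ denote $V$ with $\1$ in degree $j$. A graded extension
$0\to V[j]\to E\to V[n]\to0$ splits if $j\geq n$, since a lift of $\1$ of degree
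$n$ lies in $\Omega(E)$. It also splits if $j<n$, as we see by passing to
contragredients.

The submodule $M_1$ generated by $\Omega(M)$ is a direct sum of modules
$V[j_s]$. As the pieces of $V$ have finite dimension, the graded product
$\prod_sV[j_s]$ is also a direct sum of shifts of $V$, and $M_1$ is a direct
summand of it. So every graded extension of $V[n]$ by $M_1$ splits. If $M/M_1$
were nonzero, it would contain some $V[n]$. This would lift to $M$ and give a
vector of $\Omega(M)$ outside $M_1$. Hence $M=M_1$.

{\it The automorphism.}
Take roots $\alpha,\beta$ with $(\alpha,\beta)=-1$. Put $\ell=2$ and
$\nu=\alpha/2$ if $p$ is odd. Put $\ell=3$ and $\nu=(2\alpha+\beta)/3$ if $p=2$.
In both cases $(\nu,\alpha)=1$, and
\begin{equation}\label{POS}
|(\nu,\delta)|\leq(\delta,\delta)/2\qquad(\delta\in L).
\end{equation}
This follows from the Cauchy--Schwarz inequality, since $(\nu,\nu)\leq2/3$ and
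$(\nu,\delta)\in\frac1\ell\Z$. Let $g$ act on the part of $A$ of charge $\delta$
by $\zeta_\ell^{\ell(\nu,\delta)}$, and diagonally on $V$. It has order $\ell$
and fixes $e^{\pm\alpha}$ in each factor.

In characteristic $0$, the twisted module $V_{\nu+L}$ is the space $V_L$ on
which $e^\delta$ acts by $z^{(\nu,\delta)}Y(e^\delta,z)$ \cite{L1}. By
\eqref{MOD}, the form $V_{L,\Z}[1/\ell]$ is stable under this action. So we
obtain a $g$-twisted $A$-module $T$ on the space $A$. A vector of weight $h$ and
charge $\delta$ has degree $h+(\nu,\delta)$ in $T$, which is nonnegative by
\eqref{POS}. The vectors $t_1=\1$ and $t_2=e^{-\alpha}$ have degree $0$. The
modes of degree $0$ of $e^\alpha$ and $e^{-\alpha}$ on $T$ are the operators
$e^\alpha_1$ and $e^{-\alpha}_{-1}$ of $A$. Their product
$e^\alpha_1e^{-\alpha}_{-1}$ sends $t_1$ to $\pm t_1$ and kills $t_2$.

{\it $V^g$ is not rational.}
Substituting $z^{q_i}$ for $z$ makes $T\oplus T$ an $A^{(i)}$-module. It is
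$g$-twisted because $q_i\equiv1\pmod\ell$. Form the restricted tensor product of
these modules with respect to the vector $\tau=(t_1,t_2)$ of degree $0$. It is a
$g$-twisted $V$-module with nonnegative degrees. Let $M_n$ be the
$V^g$-submodule generated by
$$w_n=(t_1,0)^{\otimes n}\otimes\tau\otimes\tau\otimes\cdots.$$
The above product of modes, taken in the factor $A^{(n)}$, sends $w_n$ to
$\pm w_{n+1}$. Thus $M_{n+1}\subseteq M_n$. The inclusion is strict, because
$M_{n+1}$ lies in the submodule whose first $n+1$ factors are $T\oplus0$, and
$w_n$ does not. So $M_0$ is a cyclic $\N$-graded $V^g$-module of infinite
length. It is not completely reducible.
\prend

\end{document}
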